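\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cP{\mathcal{P}}
\def\frB{\mathfrak{B}}
\def\frL{\mathfrak{L}}
\def\frN{\mathfrak{N}}
\def\frQ{\mathfrak{Q}}
\def\frT{\mathfrak{T}}
\def\mm{\mathfrak{m}}
\def\pp{\mathfrak{p}}
\def\Co{\mathrm{Co}}

\begin{document}

\title{Vertex operators in the plane, Hilbert schemes and diagonal harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

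\begin{abstract}
We replace the line by the plane in Dotsenko's vertex operator construction of parking functions. The resulting spaces are local cohomology groups along zero fibres of Hilbert schemes, and their Heisenberg singular vectors are Haiman's spaces, with both gradings. We deduce that the trivariate harmonics generated from the Vandermonde determinant by derivatives and polarisation operators have dimension at most $2^n(n+1)^{n-2}$, the value predicted by Haiman, and that this value is not attained for large $n$. We also prove a coherent analogue of the Fock space theorem of Grojnowski and Nakajima. It determines all higher direct images, under the Hilbert--Chow morphism of any smooth surface, of negative line bundles and of Schur functors of dual tautological bundles in terms of the top ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of results}
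Dotsenko~\cite{Do} obtained the parking function module by applying nonnegative modes of mutually local fields to a vacuum vector. He asked how this construction is related to Haiman's spaces of sections on Hilbert schemes~\cite{Ha1,Ha2}, and whether some version of it has a geometric origin like that of the operators of Grojnowski~\cite{Gro} and Nakajima~\cite{Na}. We show that such a version exists if the fields are allowed to depend on two variables.

Fix $m\ge1$. Let $\frL^{(m)}(k)$ be the Lie algebra with generators $e_p[f]$, where $p=1,\dots,k$ is a colour and the dependence on $f\in\CC[x,y]$ is linear, and with the locality relations
$$
\sum_s\bigl[e_p[f_s],e_q[g_s]\bigr]=0\quad\text{whenever}\quad \sum_s f_s(x,y)g_s(x',y')\in(x-x',y-y')^m .
$$
Let $\frB^{(m)}(k)$ be its enveloping algebra. With one variable in place of two, these are, up to a sign convention, the relations of~\cite{Do} among nonnegative modes. The vacuum module $\frN^{(m)}(k)$ is the right module with one generator $v$ and the relations $ve_p[f]=0$ for $f(0)=0$. For $g(0)=0$, the derivation $h[g]\colon e_p[f]\mapsto e_p[gf]$ acts on it, with $v$ sent to zero. These derivations are the annihilation operators of the Heisenberg algebra, and a vector killed by all of them is called \emph{singular}.

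We write $\frL^{(m)}_n$, $\frB^{(m)}_n$ and $\frQ^{(m)}_n$ for the parts of $\frL^{(m)}(n)$, $\frB^{(m)}(n)$ and $\frN^{(m)}(n)$ that have degree one in each colour. They are bigraded $S_n$-equivariant modules over $R=\CC[x_1,y_1,\dots,x_n,y_n]$, where $x_p$ and $y_p$ multiply the argument of $e_p$ by $x$ and $y$. Put $\pp_{ij}=(x_i-x_j,y_i-y_j)$ and $J=\bigcap_{i<j}\pp_{ij}$, and let $\mm\subset R^{S_n}$ consist of the invariants without constant term. In the Hilbert scheme $H_n$ of $n$ points in the plane, let $F^0_n$ be the locus of subschemes containing the origin, and $Z_n\subset F_n^0$ the locus of those supported at the origin. Finally, $P(m)$ is the Procesi bundle twisted by $\cO(m)$; see Section~\ref{plane}.

\begin{theorem}\label{Singular}
\begin{enumerate}
\item There is an isomorphism of bigraded $S_n$-equivariant $R$-modules
$$\frQ_n^{(m)}\otimes\sgn\cong H^{n-1}_{Z_n}\bigl(F_n^0,P(m)\bigr).$$
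\item The singular vectors of $\frQ_n^{(m)}$ form a submodule isomorphic to Haiman's space $H^0(Z_n,P(m-1))=J^{m-1}/\mm J^{m-1}$. For $m=1$ this is the ring of diagonal coinvariants.
\item We have $\dim\frQ_n^{(1)}=2^n(n+1)^{n-2}$.
\end{enumerate}
\end{theorem}

Haiman conjectured that the number in (3) is the dimension of the space of diagonal harmonics in three sets of variables $x_i,y_i,z_i$. He also expected that space to be generated by operators from the Vandermonde determinant; see~\cite{Ha0} and the introduction of~\cite{Ha2}. Let $\frT_n$ be the smallest space of polynomials that contains $\prod_{i<j}(z_i-z_j)$ and is stable under all partial derivatives and all polarisation operators
$$
\sum_{i=1}^n u_i\,\partial_{w_i}^{\,k},\qquad u,w\in\{x,y,z\},\quad k\ge1 .
$$
This is the trivariate module studied in~\cite{Be}. Its expected dimension is therefore $2^n(n+1)^{n-2}$, which is also the number of labelled Tamari intervals~\cite{BPR,BCP}.

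\begin{theorem}\label{Trivariate}
\begin{enumerate}
\item As an $S_n$-module graded by the degrees in $x$ and $y$, the space $\frT_n$ embeds in $\frQ^{(1)}_n$. In particular, $\dim\frT_n\le 2^n(n+1)^{n-2}$ for every $n$.
\item There is a constant $c>0$ such that, for all sufficiently large $n$,
$$\dim\frT_n\le 2^n(n+1)^{n-2}\exp\bigl(-c\,n^{1/9}\bigr).$$
\end{enumerate}
\end{theorem}

Now let $S$ be any smooth quasi-projective surface, and let $\pi\colon S^{[n]}\to S^{(n)}$ be the Hilbert--Chow morphism. A \emph{factorisable family} is a sequence of $\mathbb Z/2$-graded vector bundles $\cE_n$ on $S^{[n]}$, together with associative and supercommutative isomorphisms between $\cE_a\boxtimes\cE_b$ and the pullback of $\cE_{a+b}$ over the locus of disjoint pairs of subschemes. Put $\cP_k=R^{k-1}\pi_*\cE_k$, with parity shifted by $k-1$. For a partition $\lambda$ of $n$, let $\alpha_\lambda\colon\prod_jS^{(\lambda_j)}\to S^{(n)}$ be the addition of cycles, and let $\Aut\lambda$ be the group permuting equal parts.

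\begin{theorem}\label{Fock}
Let $(\cE_k)$ be a factorisable family with $R^i\pi_*\cE_k^\vee=0$ for all $i>0$ and $k\le n$. Then $R^i\pi_*\cE_n$ is Cohen--Macaulay of codimension $2i$, and there is a canonical isomorphism
\begin{equation}\label{decomp}
R^i\pi_*\cE_n\cong\bigoplus_{\lambda\vdash n,\ \ell(\lambda)=n-i}\Bigl(\alpha_{\lambda*}\bigl(\cP_{\lambda_1}\boxtimes\dots\boxtimes\cP_{\lambda_{n-i}}\bigr)\Bigr)^{\Aut\lambda}.
\end{equation}
If $S$ is affine and the hypothesis holds for all $k$, then the total cohomology is a Fock space, that is, a free supercommutative algebra:
$$
\bigoplus_{n\ge0}H^*\bigl(S^{[n]},\cE_n\bigr)\cong\Sym\Bigl(\bigoplus_{k\ge1}H^{k-1}\bigl(S^{[k]},\cE_k\bigr)\Bigr).
$$
\end{theorem}

The hypothesis is \'etale local on $S^{(k)}$. By Haiman's vanishing theorem it therefore holds for $\cE_n=\cO(-m)\otimes\Lambda^\bullet(W^{[n]})^\vee$, where $m\ge0$, $W$ is any vector bundle on $S$, and $\cO(1)=\det\cO^{[n]}$ has parity $n$. Replacing $W$ by $W\otimes\CC^r$ and taking $GL_r$-isotypic components gives all Schur functors of $(W^{[n]})^\vee$. By Serre vanishing, the hypothesis also holds, for a given $n$, for any factorisable family twisted by $\cO(-m)$ with $m\gg0$.

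For the bundles $P(m)^\vee$ on $H_n$, the generators of the Fock space are dual to our Lie algebra.

\begin{theorem}\label{Lie}
The algebra $\frB^{(m)}(k)$ is Koszul, and
$$
\frL_n^{(m)}\otimes\sgn\cong\Ext_R^{2n-2}\bigl(H^{n-1}(H_n,P(m)^\vee),R\bigr).
$$
This module is free over $\CC[x_1,y_1]$ of rank $\bigl(m(m+1)\bigr)^{n-1}n^{n-3}$.
\end{theorem}

\subsection{Outline of the paper}
The proofs rest on one balance: merging two points of a surface is a condition of codimension two, while it raises the projective dimension of Haiman's ideals by at most one.

Section~\ref{summary} contains the geometry. Its deep inputs are Haiman's theorems and a known formula for the Hilbert series of $J^m$. Formula~\eqref{decomp} is modelled on the topological decomposition of G\"ottsche and Soergel~\cite{GS}. For classes in $K$-theory, an exponential formula is given by Okounkov's factorisation lemma~\cite{Ok}; Theorem~\ref{Fock} concerns the individual sheaves. The closest earlier computations are those of Scala~\cite{Sc1} and Krug~\cite{Kr} for tautological bundles, and Scala's resolutions of the invariants of $J$ for $n=3,4$~\cite{Sc2}.

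In Section~\ref{main} we resolve our spaces by cobar complexes and prove the four theorems. In one variable, Koszul duality between local fields and functions vanishing on diagonals is due to Dotsenko, Feigin and Reineke~\cite{DFR}; see also~\cite{DM,Ro}. Locality in several variables is that of Lie pseudoalgebras~\cite{BDK}. We also borrow Mayer's expansion in connected graphs, the parametrisation of curvilinear schemes by jets of curves as in~\cite{BS}, and the fact that a walk indexed by a random tree has range about $n^{1/4}$~\cite{CS}. Other conjectures of Haiman in dimension three were recently disproved by Ercan~\cite{Er}, whose estimates also involve the degree scale $n^{4/3}$ used below.

The appendix lists further consequences and some questions that we do not settle.

The ground field is $\CC$. The zero sheaf counts as Cohen--Macaulay of every codimension. We write $\ch$ for the Hilbert series in which $q$ and $t$ record the degrees in $x$ and $y$.

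\section{Hilbert schemes: a summary}\label{summary}

\subsection{General statements}
We recall the standard properties of $\pi\colon S^{[n]}\to\Sigma=S^{(n)}$. The variety $\Sigma$ is Gorenstein, $\pi$ is a crepant resolution, and the fibre over a cycle with $\ell$ distinct points has dimension $n-\ell$. Hence $R^i\pi_*$ of any coherent sheaf is supported on the closed set $\Sigma_i$ of cycles with at most $n-i$ distinct points, which has codimension $2i$. Put $\DD=R\mathcal Hom(-,\cO_\Sigma)$. For a vector bundle $\cE$, Grothendieck duality reads
\begin{equation}\label{duality}
R\pi_*\cE\cong\DD(R\pi_*\cE^\vee).
\end{equation}

\begin{lemma}\label{generic}
For every factorisable family, there is a canonical isomorphism~\eqref{decomp} over $\Sigma\setminus\Sigma_{i+1}$.
\end{lemma}

\begin{proof}
Over this open set, both sides are supported on the disjoint union of the closed strata $\Sigma_\lambda$ of cycles of type $\lambda$, where $\ell(\lambda)=n-i$. Fix such a $\lambda$. The map $\alpha_\lambda$ is \'etale on the open set $V$ of tuples with disjoint supports, and the base change of $\pi$ to $V$ is the product of the Hilbert--Chow morphisms. Since $i=\sum(\lambda_j-1)$ is the top degree, flat base change and the K\"unneth formula identify $\alpha_\lambda^*R^i\pi_*\cE_n$ with $\boxtimes_j\cP_{\lambda_j}$ on $V$. With our parity convention this identification is $\Aut\lambda$-equivariant.

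The preimage of $\Sigma_\lambda$ in $V$ consists of the tuples $(\lambda_jp_j)_j$ with distinct $p_j$. It contains the part of the support of $\boxtimes_j\cP_{\lambda_j}$ lying over $\Sigma\setminus\Sigma_{i+1}$, and it is an $\Aut\lambda$-torsor over $\Sigma_\lambda$. By \'etaleness, its infinitesimal neighbourhoods are torsors over those of $\Sigma_\lambda$. The lemma follows by descent.
\end{proof}

\begin{lemma}\label{depth}
Let $G$ be a coherent sheaf on a Gorenstein variety, and put $E^j=\mathcal Ext^j(G,\cO)$. Assume that the support of $E^j$ has codimension at least $2j$ for all $j$, and that $E^j$ is Cohen--Macaulay of codimension $2j$ for $j<i$. Then $E^i$ has depth at least two along every closed set of codimension at least $2i+2$.
\end{lemma}

\begin{proof}
Put $K=\DD G$ and consider the exact triangle
$$
\DD(\tau_{\ge i}K)\longrightarrow G\longrightarrow\DD(\tau_{<i}K).
$$
For $j<i$, the complex $\DD(E^j[-j])$ is a sheaf placed in degree $j$. So the third term lies in degrees at most $i-1$, and the first in degrees at most $i$. For every $j$, the support condition places $\DD(E^j[-j])$ in degrees at least $j$, so the first term also lies in degrees at least $i$. It is therefore $G_i[-i]$ for a sheaf $G_i$ supported in codimension at least $2i$, and biduality gives $E^i=\mathcal Ext^{2i}(G_i,\cO)$.

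Locally, choose a regular sequence of length $2i$ annihilating $G_i$, with zero scheme $Y$. Then $E^i\cong\mathcal Hom(G_i,\cO_Y)$ is the kernel of a map of free modules on the Cohen--Macaulay scheme $Y$. Such a kernel has depth at least two along closed sets of codimension at least two in $Y$.
\end{proof}

\subsection{A particular case}\label{plane}
Let $S=\CC^2$. Denote by $F_n\subset H_n\times\CC^2$ the universal family, and by $B$ the tautological bundle of algebras, so that $F_n=\Spec B$. We have $B=\cO\oplus B'$, where $B'$ is the kernel of the trace, and $\cO(1)=\det B=\det B'$. We define $F_n^0\subset H_n$ as the scheme-theoretic fibre of $F_n$ over $0\in\CC^2$.

The isospectral Hilbert scheme $\rho\colon X_n\to H_n$ is the blowup of $\Spec R$ along $J$. We put $P(m)=\rho_*(J^m\cO_{X_n})$, with its natural action of $S_n$, and $P=P(0)$. Thus $P(m)=P\otimes\cO(m)\otimes\sgn^{m}$. We use the following results of Haiman, from \cite[Section~3]{Ha1} and \cite[Section~2]{Ha2}.

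\begin{itemize}
\item[(H1)] The map $\rho$ is finite and flat, and $X_n\times_{H_n}F_n$ is reduced. Moreover $H^0(H_n,P(m))=J^m=\bigcap_{i<j}\pp_{ij}^m$.
\item[(H2)] The bundle $P\otimes B^{\otimes l}$ has no higher cohomology, and the natural map from $R\otimes\CC[x,y]^{\otimes l}$ to its space of sections $R(n,l)$ is surjective. Its space of sections on $Z_n$ is $R(n,l)/\mm R(n,l)$.
\item[(H3)] The subscheme of $H_n$ defined by $\mm$ is $Z_n$, and it is integral of dimension $n-1$. Inside $F_n$ it is locally cut out by the regular sequence formed by $x$, $y$ and a basis of $B'$.
\item[(H4)] Over the open set where $1,x,\dots,x^{n-1}$ is a basis of $B$, the scheme $X_n$ is the affine space with coordinates $x_1,\dots,x_n,a_0,\dots,a_{n-1}$, and $y_i=\sum_ka_kx_i^k$.
\end{itemize}
Since $\cO(m)$ is a direct summand of $B^{\otimes mn}$, statement (H2) also applies to $P(m)$ and $P(m)\otimes B$.

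We also use the Hilbert series of $J^m$. Define $\phi\colon\mathbb Z\to\mathbb Z$ by $\phi(-k)=\phi(k+1)=\max(m-k,0)$ for $k\ge0$, and write $|a|=\sum a_i$. Then
\begin{equation}\label{series}
\ch J^m=\frac1{(1-t)^n}\sum_{a\in\mathbb Z_{\ge0}^n}q^{|a|}\prod_{i<j}t^{\phi(a_j-a_i)}.
\end{equation}
For $m=1$ this follows from~\cite{EH,GH}; for general $m$ see~\cite{CM,Tu}. The case $m>1$ is needed only for the rank in Theorem~\ref{Lie}.

\begin{proposition}\label{local}
Put $M=J^m\cap\bigcap_{i=1}^n(x_i,y_i)$. Then $\pd_RJ^m\le n-1$ and $\pd_RM\le n$, and the local cohomology of $M$ at the origin satisfies
$$H^n_0(M)\cong H^{n-1}_{Z_n}(F_n^0,P(m)).$$
\end{proposition}

\begin{proof}
Translations give $F_n\cong F_n^0\times\CC^2$. So $F_n^0$ is Cohen--Macaulay of dimension $2n-2$, and it has the Koszul resolution
$$0\to B\to B^{\oplus2}\to B\to\cO_{F^0_n}\to0.$$
By (H2), the sheaf $P(m)|_{F_n^0}$ has no higher cohomology, and its space of sections is the quotient of $H^0(P(m)\otimes B)$ by $(x,y)$. Again by (H2), the space $H^0(P(m))$ maps onto this quotient. Hence $P(m)\otimes\cI$ has no higher cohomology, where $\cI$ is the ideal of $F_n^0$.

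Translations and (H1) show that $\rho^{-1}(F_n^0)$ is reduced. It is the union of the loci $x_i=y_i=0$ in $X_n$. Each of these is a slice for the translations, so it is irreducible and meets the locus of distinct points. It follows that $H^0(P(m)\otimes\cI)=M$. We obtain
$$
H^p_0(J^m)=H^p_{Z_n}(H_n,P(m)),\qquad H^p_0(M)=H^p_{Z_n}(H_n,P(m)\otimes\cI).
$$
The first group vanishes for $p\le n$, because $Z_n$ has codimension $n+1$ in $H_n$. For $p\le n$ the second group is therefore $H^{p-1}_{Z_n}(F_n^0,P(m))$. This vanishes for $p<n$, because $Z_n$ has codimension $n-1$ in $F_n^0$. The bounds on projective dimension follow from the Auslander--Buchsbaum formula.
\end{proof}

\begin{proposition}\label{socle}
Let $N=H^{n-1}_{Z_n}(F_n^0,P(m))\otimes\sgn$, and let $N_k\subset N$ be the annihilator of $\mm^{k+1}$, with $N_{-1}=0$. There are bigraded $S_n$-equivariant $R$-linear embeddings
$$
N_k/N_{k-1}\hookrightarrow H^0\bigl(Z_n,P(m-1)\otimes\Sym^kB'^{\vee}\bigr),
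$$
and the embedding for $k=0$ is an isomorphism.
\end{proposition}

\begin{proof}
By (H3), the inclusion $Z_n\subset F_n^0$ is a regular immersion of codimension $n-1$, with conormal bundle $B'|_{Z_n}$ and with ideal generated by $\mm$. So $\cH=\cH^{n-1}_{Z_n}(\cO_{F^0_n})$ is the only nonzero local cohomology sheaf, and $N=H^0(P(m)\otimes\cH)\otimes\sgn$. Let $\cH_k\subset\cH$ be the annihilator of $\mm^{k+1}$. As for any regular immersion,
$$
\cH_k/\cH_{k-1}\cong\bigl(\det B'^\vee\otimes\Sym^kB'^\vee\bigr)\big|_{Z_n}.
$$
Now tensor with $P(m)\otimes\sgn$ and take sections, using $P(m)\otimes\cO(-1)\otimes\sgn=P(m-1)$.
\end{proof}

\section{The main theorems}\label{main}

\subsection{Cobar complexes}
For a finite set $K$ of colours, let $R_K=\CC[x_i,y_i: i\in K]$, and consider its ideals
$$
A_K=\bigcap_{i\ne j\in K}\pp_{ij}^m,\qquad M_K=A_K\cap\bigcap_{i\in K}(x_i,y_i).
$$
In particular $A_\varnothing=M_\varnothing=\CC$. A tensor product of ideals in disjoint sets of variables is the intersection of their extensions. Hence $A_{K\sqcup L}\subset A_K\otimes A_L$ and $M_{K\sqcup L}\subset M_K\otimes A_L$.

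Let $I$ be a set of $n\ge1$ colours. We define a complex of $R_I$-modules by
$$
D_{n-k}(I)=\bigoplus M_{I_0}\otimes A_{I_1}\otimes\dots\otimes A_{I_k}\cdot[I_0\,\|\,I_1|\dots|I_k].
$$
The sum is over ordered decompositions $I=I_0\sqcup\dots\sqcup I_k$ in which only $I_0$ may be empty. The differential is $\sum_{j=0}^k(-1)^j\delta_j$, where $\delta_j$ splits the block $I_j$ into two consecutive blocks in all allowed ways and acts on coefficients by inclusion. The terms with $I_0=\varnothing$ form a subcomplex $C(I)$. The top terms of these complexes are $D_n(I)=M_I$ and $C_{n-1}(I)=A_I$. By Proposition~\ref{local},
\begin{equation}\label{pd}
\pd C_d(I)\le d,\qquad \pd D_d(I)\le d .
\end{equation}
For $I=\{1,\dots,n\}$ we write simply $C$ and $D$.

\begin{lemma}\label{H0}
We have $H_0(C)\cong\frB_n^{(m)}\otimes\sgn$ and $H_0(D)\cong\frQ_n^{(m)}\otimes\sgn$.
\end{lemma}

\begin{proof}
Identify $C_0=D_0$ with the multilinear part of the free associative algebra by
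$$
\prod_if_i(x_i,y_i)\cdot[\varnothing\,\|\,\sigma_1|\dots|\sigma_n]\longmapsto\sgn(\sigma)\,e_{\sigma_1}[f_{\sigma_1}]\cdots e_{\sigma_n}[f_{\sigma_n}].
$$
A summand of $C_1$ has one block of size two, and its image consists of the locality relations in that position. The other summands of $D_1$ have $|I_0|=1$, and their images are the vacuum relations.
\end{proof}

\begin{lemma}\label{factor}
Let $p=(p_i)$ be a point of $(\CC^2)^I$.
\begin{enumerate}
\item Suppose that $I=I'\sqcup I''$, with both parts nonempty and $p_i\ne p_j$ for all $i\in I'$, $j\in I''$. Then near $p$ the complex $C(I)$ is homotopy equivalent to $C(I')\otimes C(I'')$, and $D(I)$ to $D(I')\otimes D(I'')$.
\item If $p\ne0$, then $D(I)$ is exact near $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Allowing all blocks to be empty gives the usual cosimplicial cobar construction. Its cofaces split a block or append an empty one, and its codegeneracies delete a block if it is empty and act by zero otherwise. The complex $D(I)$ is its normalisation, and so is $C(I)$ if we require $I_0=\varnothing$. Near $p$ we have $A_K=A_{K\cap I'}\otimes A_{K\cap I''}$, and likewise for $M_K$. So near $p$ the cosimplicial module for $I$ is the levelwise tensor product of those for $I'$ and $I''$. The Eilenberg--Zilber theorem gives (1).

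If all $p_i$ are nonzero, then $M_K=A_K$ near $p$. In this case a contracting homotopy sends $[\varnothing\,\|\,I_1|\dots|I_k]$ to $[I_1\,\|\,I_2|\dots|I_k]$ and all other symbols to zero. The general case of (2) follows by applying (1) with $I'=\{i:p_i=0\}$.
\end{proof}

The next statement is a form of the acyclicity lemma of Peskine and Szpiro.

\begin{lemma}\label{acyclic}
Let $Y\subset\Spec R$ be a closed set of codimension $2r$. Let $K_r\to\dots\to K_0$ be a complex of finitely generated modules with $\pd K_d\le d$, such that $H_j(K)$ is supported on $Y$ for $j>0$. Then $H_j(K)=0$ for $j>0$, and $H^0_Y(H_0(K))\cong H^r_Y(K_r)$.
\end{lemma}

\begin{proof}
By the support condition, the cohomology of $R\Gamma_Y(K)$ is $H_j(K)$ in degree $-j<0$, and $H^0_Y(H_0(K))$ in degree zero. It is also the abutment of a spectral sequence with the terms $H^p_Y(K_d)$ in total degree $p-d$. Such a term vanishes unless $p\ge2r-d$, that is, unless $p-d\ge2(r-d)$. So there are no terms of negative total degree, and all terms of total degree $0$ or $1$ have $d=r$. Since the differentials decrease $d$, the only term of total degree zero, $H^r_Y(K_r)$, survives.
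\end{proof}

\subsection{Labelled trees}
Write $[n]=\{1,\dots,n\}$, and define series $\mathsf A$, $\mathsf M$ and coefficients $L_n(q,t)$ by
$$
\mathsf A=\sum_{n\ge0}\ch A_{[n]}\frac{(-u)^n}{n!},\quad
\mathsf M=\sum_{n\ge0}\ch M_{[n]}\frac{(-u)^n}{n!},\quad
-\log\mathsf A=\sum_{n\ge1}L_n\frac{u^n}{n!}.
$$
Summing a geometric series in $1-\mathsf A$, we see that the graded Euler characteristics of $C$ and $D$ have exponential generating functions $1/\mathsf A$ and $\mathsf M/\mathsf A$.

\begin{lemma}\label{trees}
The value of $(1-q)(1-t)L_N$ at $t=1$ is
$$
\frac{1}{1+q+\dots+q^{N-1}}\sum_T\ \sum_{\min a=0}q^{|a|}\prod_{\{i<j\}\in T}\phi(a_j-a_i),
$$
where $T$ runs over the trees on $[N]$. The value of this expression at $q=1$ is $(m(m+1))^{N-1}N^{N-3}$.
\end{lemma}

\begin{proof}
In~\eqref{series}, write $t^\phi=1+(t^\phi-1)$ and expand the product as a sum over graphs. The weight of a graph is the product of the weights of its components, and the weight of a component depends only on the relative order of its vertices. The exponential formula gives
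$$
(1-t)L_N=(t-1)^{1-N}\sum_{G\text{ connected}}\ \sum_{a\in\mathbb Z_{\ge0}^N}q^{|a|}\prod_{\{i<j\}\in G}\bigl(t^{\phi(a_j-a_i)}-1\bigr).
$$
Adding a constant to all $a_i$ accounts for a factor $1/(1-q^N)$, and only finitely many $a$ with $\min a=0$ contribute. At $t=1$ only the graphs with $N-1$ edges survive. The last assertion follows from Cayley's formula and $\sum_k\phi(k)=m(m+1)$.
\end{proof}

For $m=1$ the sum runs over \emph{decorated trees}. These are the pairs $(T,a)$ with $\min a=0$ and $a_j-a_i\in\{0,1\}$ for each edge $\{i<j\}$ of $T$. There are $2^{N-1}N^{N-2}$ of them.

\begin{lemma}\label{tail}
For $h>0$, the proportion of decorated trees on $[N]$ with $|a|\ge hN$ is at most
$$
2N^2\sum_{\ell=1}^{N-1}\exp\Bigl(-\frac{\ell^2}{2N}-\frac{h^2}{8\ell}\Bigr).
$$
\end{lemma}

\begin{proof}
Such a tree contains a path $v_0,\dots,v_\ell$ with $a_{v_\ell}-a_{v_0}\ge h$. There are at most $N^{\ell+1}e^{-\ell^2/2N}$ sequences of $\ell+1$ distinct vertices. By Cayley's formula for rooted forests, each of them is a path in a proportion $(\ell+1)N^{-\ell}\le N^{1-\ell}$ of all trees. Along such a path,
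$$
a_{v_\ell}-a_{v_0}=\sum_{r=1}^\ell\varepsilon_r\operatorname{sign}(v_r-v_{r-1}),
$$
where the $\varepsilon_r$ are independent and uniform in $\{0,1\}$. When the sequence is chosen uniformly, the distribution of this sum is unchanged if the $v_r$ are replaced by independent uniform points of $[0,1]$. The summands then have mean zero and lie in $[-1,1]$. Those with $r$ even are independent, and so are those with $r$ odd. Hoeffding's inequality, applied to each of the two groups, shows that the sum is at least $h$ with probability at most $2e^{-h^2/8\ell}$. A union bound finishes the proof.
\end{proof}

\subsection{Three sets of variables}
Let $n\ge2$, and let $\Co$ be the quotient of $\CC[z_1,\dots,z_n]$ by the symmetric polynomials without constant term. It has dimension $n!$. Introduce variables $c_1,\dots,c_{n-1},d_1,\dots,d_{n-1}$, put $c(T)=\sum c_kT^k$ and $d(T)=\sum d_kT^k$, and define
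$$
\theta\colon R[z_1,\dots,z_n]\to\Co[c,d],\qquad x_i\mapsto c(z_i),\quad y_i\mapsto d(z_i),\quad z_i\mapsto z_i .
$$
We give $c_k$, $d_k$ and $z_i$ the bidegrees $(1,0)$, $(0,1)$ and $(0,0)$, and regard $\Co[c,d]$ as an $R$-module through $\theta$.

\begin{lemma}\label{apolar}
With respect to the pairing $\langle f,g\rangle=(f(\partial)g)(0)$, the space $\frT_n$ is orthogonal to $\ker\theta$.
\end{lemma}

\begin{proof}
The ideal $\ker\theta$ is homogeneous in each set of variables; for the degree in $z$, give $c_k$ and $d_k$ the weight $-k$. Its intersection with $\CC[z]$ is the ideal defining $\Co$, so $\ker\theta$ is orthogonal to the Vandermonde determinant. Partial derivatives are adjoint to multiplications, and polarisation operators are adjoint to the derivations $\xi=\sum_iw_i^k\partial_{u_i}$. It remains to show that each such $\xi$ preserves $\ker\theta$.

Give the polynomials $c$ and $d$ constant terms $c_0$ and $d_0$. The formulas $x_i=c(z_i)$, $y_i=d(z_i)$ then embed $R[z]$ in the polynomial ring $\widetilde R=\CC[z,c_0,\dots,c_{n-1},d_0,\dots,d_{n-1}]$. The two rings become equal when the Vandermonde determinant is inverted, and $\xi$ extends to this localisation. There,
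$$
\sum_k\xi(c_k)z_i^k=\xi(x_i)-c'(z_i)\xi(z_i)=g(z_i)
$$
for a polynomial $g\in\widetilde R[T]$ that does not depend on $i$. So $\sum_k\xi(c_k)T^k$ is the remainder of $g$ modulo $\prod_i(T-z_i)$, and $\xi(c_k)\in\widetilde R$. The same holds for $d_k$, so $\xi$ preserves $\widetilde R$.

Let $\mathfrak n$ be the space of $S_n$-invariants in $R[z]$ without constant term. It is preserved by $\xi$, and by Weyl's theorem it is generated by the polarised power sums. These vanish modulo $c_0$, $d_0$ and the power sums of positive degree in $z$. Conversely, modulo the power sums in $z$ we have $\sum x_i\equiv nc_0$ and $\sum y_i\equiv nd_0$. Hence the target of $\theta$ is $\widetilde R/\mathfrak n\widetilde R$, and $\ker\theta=R[z]\cap\mathfrak n\widetilde R$ is preserved by $\xi$.
\end{proof}

\begin{lemma}\label{curves}
There is a bigraded $S_n$-equivariant $R$-linear embedding
$$
\bigoplus_{k\ge0}H^0\bigl(Z_n,P\otimes\Sym^kB'^\vee\bigr)\hookrightarrow\Co[c,d].
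$$
\end{lemma}

\begin{proof}
The source is the space of sections of the pullback of $P$ to the total space $U$ of $B'|_{Z_n}$. The scheme $U$ is integral. Its points are the pairs formed by an ideal $\mathfrak a\in Z_n$ and a nilpotent element of $\CC[x,y]/\mathfrak a$.

Let $V\subset\Spec\CC[c,d]$ be the open set where $(c_1,d_1)\ne(0,0)$. A point of $V$ defines a surjection $\CC[x,y]\to\CC[T]/T^n$ by $x\mapsto c(T)$, $y\mapsto d(T)$. Its kernel and the element $T$ define a morphism $\gamma\colon V\to U$, equivariant for the torus that scales $x$ and $y$. The image of $\gamma$ is the nonempty open set where the chosen element generates the algebra. Since $P$ is locally free, pulling back sections along $\gamma$ is injective.

Where $c_1\ne0$, statement (H4) identifies $\gamma^*P$ with the trivial bundle whose fibre is the coinvariant algebra of $x_1,\dots,x_n$. The invertible substitution $x_i=c(z_i)$ turns this into $\cO\otimes\Co$, with $y_i=d(z_i)$. The same holds where $d_1\ne0$, with $x$ and $y$ exchanged. The two identifications agree on the generators $x_i,y_i$ of $P$, so $\gamma^*P=\cO_V\otimes\Co$. The complement of $V$ has codimension two, so the space of sections of this bundle is $\Co[c,d]$.
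\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{Singular}]
(1) By Lemma~\ref{factor}, all homology of $D$ is supported at the origin. By~\eqref{pd}, Lemma~\ref{acyclic} applies with $Y=\{0\}$ and $r=n$. Together with Lemma~\ref{H0}, it shows that $D$ resolves $\frQ_n^{(m)}\otimes\sgn$, and that this finite-dimensional module is $H^n_0(M_{[n]})$. Now apply Proposition~\ref{local}.

(2) The operator $h[g]$ acts on $\frQ_n^{(m)}$ as multiplication by $\sum_ig(x_i,y_i)$. These elements generate $\mm$, so the singular vectors form the annihilator of $\mm$. The claim follows from Proposition~\ref{socle} with $k=0$, and from (H1) and (H2).

(3) Let $m=1$. Measuring the first $n$ points from the last one identifies $A_{[n+1]}$ with $M_{[n]}\otimes\CC[x_{n+1},y_{n+1}]$. Hence $\mathsf M=-(1-q)(1-t)\,d\mathsf A/du$. Since $D$ is a resolution, comparing coefficients in $\mathsf M/\mathsf A$ gives $\ch\frQ_n^{(1)}=(1-q)(1-t)L_{n+1}$. By Lemma~\ref{trees},
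\begin{equation}\label{Qtrees}
(1+q+\dots+q^n)\,\ch\frQ_n^{(1)}\big|_{t=1}=\sum_{(T,a)}q^{|a|},
\end{equation}
where the sum is over the decorated trees on $[n+1]$. It remains to put $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Trivariate}]
(1) We may assume $n\ge2$. Filter $\frQ_n^{(1)}$ by the annihilators of the powers of $\mm$. By Theorem~\ref{Singular}(1), Proposition~\ref{socle} and Lemma~\ref{curves}, the module $\gr\frQ_n^{(1)}$ is a bigraded $R$-submodule of $\Co[c,d]$. All defining relations of $\frQ_n^{(1)}$ have positive degree, so its part of bidegree $(0,0)$ has dimension $n!$. The part of $\Co[c,d]$ of that bidegree is $\Co$, which has the same dimension. So $\gr\frQ_n^{(1)}$ contains $\Co$. It therefore contains $R\cdot\Co$, which is the image of $\theta$. By Lemma~\ref{apolar}, the space $\frT_n$ embeds in the graded dual of this image. Representations of $S_n$ are semisimple and self-dual, so the claim follows.

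(2) Put $s=\lfloor n^{4/3}/3\rfloor$. The polynomials of degree less than $s$ in each of the three sets of variables form a space of dimension at most
$$
\binom{n+s}{n}^3\le\bigl(e(1+s/n)\bigr)^{3n}\le n^n
$$
for large $n$, because $e<3$. The space $\frT_n$ is trigraded and stable under $\mathfrak{gl}_3$, so its Hilbert series is symmetric in the three sets. By (1),
$$
\dim\frT_n\le n^n+3\beta\dim\frQ_n^{(1)},
$$
where $\beta$ is the fraction of the dimension of $\frQ_n^{(1)}$ lying in $x$-degrees at least $s$. By~\eqref{Qtrees}, $\beta$ is at most the proportion of decorated trees on $[n+1]$ with $|a|\ge s$.

Apply Lemma~\ref{tail} with $N=n+1$ and $h=s/N$, so that $h\ge n^{1/3}/4$ for large $n$. If $\ell\le n^{5/9}$, then $h^2/8\ell\ge n^{1/9}/128$. Otherwise $\ell^2/2N\ge n^{1/9}/4$. Thus $\beta\le2N^3\exp(-n^{1/9}/128)$. Finally, $n^n\le2^{-n}N^2\dim\frQ_n^{(1)}$. So any $c<1/128$ will do.
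\end{proof}

\begin{proof}[Proof of Theorem~\ref{Fock}]
Put $E^i=R^i\pi_*\cE_n$. By the hypothesis and~\eqref{duality}, we have $E^i=\mathcal Ext^i(\pi_*\cE_n^\vee,\cO_\Sigma)$, and this sheaf is supported on $\Sigma_i$. We use induction on $n$, and for fixed $n$, induction on $i$. By Lemma~\ref{depth}, $E^i$ has depth at least two along closed sets of codimension at least $2i+2$.

Suppose $i<n-1$. Every partition in~\eqref{decomp} then has all its parts smaller than $n$, so each $\cP_{\lambda_j}$ is Cohen--Macaulay of dimension two. Exterior products, finite direct images and direct summands preserve the Cohen--Macaulay property. So the right side of~\eqref{decomp} is Cohen--Macaulay of codimension $2i$. Both sides now have depth at least two along $\Sigma_{i+1}$, and hence they are the direct images of their restrictions to $\Sigma\setminus\Sigma_{i+1}$. These restrictions are isomorphic by Lemma~\ref{generic}.

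For $i=n-1$, formula~\eqref{decomp} is the definition of $\cP_n$. This sheaf is supported on a surface, and it has depth at least two at closed points, which have codimension $2i+2$. So it is Cohen--Macaulay of codimension $2i$. For $i\ge n$ both sides vanish. The statement for affine $S$ follows by taking global sections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lie}]
Let $\Delta\subset\Spec R$ be the small diagonal, which has codimension $2n-2$. By~\eqref{duality} and the isomorphism $R\!\Hom_{R^{S_n}}(R,R^{S_n})\cong R$, we have
$$
E^i:=H^i(H_n,P(m)^\vee)\cong\Ext^i_R(J^m,R).
$$
The bundles $(P(m)\otimes(\CC^n)^{\otimes k})^{S_k}$ on the schemes $H_k$ form a factorisable family, since $J$ factorises when the points split into disjoint groups. They have no higher cohomology, and for $k=n$ they contain $P(m)$ as a direct summand. Theorem~\ref{Fock}, applied to the dual family, shows that $E^i$ is Cohen--Macaulay of codimension $2i$.

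By biduality, $J^m$ is an iterated extension of the complexes $\Ext_R^{2i}(E^i,R)[-i]$, and the one with $i=n-1$ maps to $J^m$. For $i<n-1$, the local cohomology of such a complex along $\Delta$ lies in degrees at least $(2n-2-2i)+i\ge n$. Therefore
\begin{equation}\label{top}
H^{n-1}_\Delta(J^m)\cong\Ext_R^{2n-2}(E^{n-1},R).
\end{equation}
This is a Cohen--Macaulay module of dimension two supported on $\Delta$, so it is free over $\CC[x_1,y_1]$.

We now prove by induction on $n$ that $C$ has homology only in degree zero and that $\frL_n^{(m)}\otimes\sgn$ is the module~\eqref{top}. By Lemma~\ref{factor}(1) and the induction hypothesis, the higher homology of $C$ is supported on $\Delta$. Lemma~\ref{acyclic} with $r=n-1$ shows that it vanishes, and that
$$
H^0_\Delta(\frB_n^{(m)})\otimes\sgn\cong H^{n-1}_\Delta(J^m).
$$
The Poincar\'e--Birkhoff--Witt symmetrisation map is an $R$-linear isomorphism
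$$
\bigoplus_{\Pi}\ \bigotimes_{K\in\Pi}\frL^{(m)}_{|K|}\cong\frB_n^{(m)},
$$
where $\Pi$ runs over the set partitions of $[n]$. By induction, the summands with at least two blocks are Cohen--Macaulay of dimension at least four, so they have no sections supported on $\Delta$. The remaining summand $\frL_n^{(m)}$ is supported on $\Delta$. Indeed, after localising at a point as in Lemma~\ref{factor}(1), the relations say that the generators with colours in $I'$ commute with those with colours in $I''$, and then every Lie monomial involving both kinds vanishes. So $H^0_\Delta(\frB_n^{(m)})=\frL_n^{(m)}$, which completes the induction.

Tensor $C$ with $\sgn\otimes(\CC^k)^{\otimes n}$ over $S_n$ and sum over $n$. The result is the cobar construction of a graded coalgebra. Its homology is concentrated on the diagonal and equals $\frB^{(m)}(k)$, so this algebra is Koszul. Finally, the exponential generating function of $\ch\frB_n^{(m)}$ is $1/\mathsf A$, and the symmetrisation isomorphism gives $\ch\frL_n^{(m)}=L_n$. The rank is then given by Lemma~\ref{trees}.
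\end{proof}

\section*{Appendix: remarks and open problems}

\subsection*{Projective surfaces}
Suppose, in Theorem~\ref{Fock}, that the sheaves $\cP_k$ with $k\le n$ have no higher cohomology. By~\eqref{decomp} and the K\"unneth formula, neither do the sheaves $R^i\pi_*\cE_n$. The Leray spectral sequence then degenerates, and the Fock space formula computes every group $H^i(S^{[n]},\cE_n)$. On a projective surface this can always be arranged by twisting with the line bundles induced by a high power of an ample bundle on $S$.

\subsection*{A third grading}
The filtration by annihilators of powers of $\mm$ makes $\gr\frQ_n^{(1)}$ a trigraded $S_n$-module of dimension exactly $2^n(n+1)^{n-2}$. Its part of degree zero for the new grading is the ring of diagonal coinvariants in two sets of variables. We have no formula for its trigraded character. We also do not know the exact dimension of $\frT_n$, or the least $n$ for which the inequality in Theorem~\ref{Trivariate}(1) is strict. Theorem~\ref{Trivariate} concerns $\frT_n$ only, and gives no upper bound for the full space of trivariate harmonics.

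\subsection*{Fields of one variable}
Theorem~\ref{Singular} produces both of Haiman's gradings without any filtration, at the price of a second variable. The conjecture in~\cite{Do} on filtrations of the one-variable spaces, and the relation to rational Cherednik algebras suggested there, are different statements, and we do not prove them here.

\begin{thebibliography}{BDK}

\bibitem[BDK]{BDK} B.~Bakalov, A.~D'Andrea, V.~Kac, \emph{Theory of finite pseudoalgebras}, Adv. Math. 162 (2001).

\bibitem[BS]{BS} G.~B\'erczi, A.~Szenes, \emph{Thom polynomials of Morin singularities}, Ann. of Math. 175 (2012).

\bibitem[Be]{Be} F.~Bergeron, \emph{$(GL_k\times S_n)$-modules of multivariate diagonal harmonics}, arXiv:2003.07402.

\bibitem[BPR]{BPR} F.~Bergeron, L.-F.~Pr\'eville-Ratelle, \emph{Higher trivariate diagonal harmonics via generalized Tamari posets}, J. Comb. 3 (2012).

\bibitem[BCP]{BCP} M.~Bousquet-M\'elou, G.~Chapuy, L.-F.~Pr\'eville-Ratelle, \emph{The representation of the symmetric group on $m$-Tamari intervals}, arXiv:1202.5925.

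\bibitem[CM]{CM} E.~Carlsson, A.~Mellit, \emph{A combinatorial formula for the nabla operator}, arXiv:2012.01627.

\bibitem[CS]{CS} P.~Chassaing, G.~Schaeffer, \emph{Random planar lattices and integrated superBrownian excursion}, Probab. Theory Related Fields 128 (2004).

\bibitem[Do]{Do} V.~Dotsenko, \emph{Parking functions and vertex operators}, arXiv:0809.3683.

\bibitem[DFR]{DFR} V.~Dotsenko, E.~Feigin, M.~Reineke, \emph{Koszul algebras and Donaldson--Thomas invariants}, Lett. Math. Phys. 112 (2022).

\bibitem[DM]{DM} V.~Dotsenko, S.~Mozgovoy, \emph{DT invariants from vertex algebras}, arXiv:2108.10338.

\bibitem[EH]{EH} B.~Elias, M.~Hogancamp, \emph{On the computation of torus link homology}, Compos. Math. 155 (2019).

\bibitem[Er]{Er} E.~Ercan, \emph{Counterexamples to Haiman's conjectures in every dimension greater than two}, arXiv:2611.41207.

\bibitem[GH]{GH} E.~Gorsky, M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).

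\bibitem[GS]{GS} L.~G\"ottsche, W.~Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993).

\bibitem[Gro]{Gro} I.~Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).

\bibitem[Ha0]{Ha0} M.~Haiman, \emph{Conjectures on the quotient ring by diagonal invariants}, J. Algebraic Combin. 3 (1994).

\bibitem[Ha1]{Ha1} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Ha2]{Ha2} M.~Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. 149 (2002); arXiv:math/0201148.

\bibitem[Kr]{Kr} A.~Krug, \emph{Extension groups of tautological sheaves on Hilbert schemes}, arXiv:1111.4263.

\bibitem[Na]{Na} H.~Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).

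\bibitem[Ok]{Ok} A.~Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem[Ro]{Ro} M.~Roitman, \emph{Combinatorics of free vertex algebras}, J. Algebra 255 (2002).

\bibitem[Sc1]{Sc1} L.~Scala, \emph{Cohomology of the Hilbert scheme of points on a surface with values in representations of tautological bundles}, arXiv:0710.3072.

\bibitem[Sc2]{Sc2} L.~Scala, \emph{Notes on diagonals of the product and symmetric variety of a surface}, arXiv:1510.04889.

\bibitem[Tu]{Tu} J.~P.~Turner, \emph{A filtered basis for Haiman ideals}, arXiv:2611.28264.

\end{thebibliography}

\end{document}
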